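\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{EG}[Thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bI}{{\bf I}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{Counting maps from a fixed curve to a toric variety}
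\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the number of maps from a fixed pointed curve to an
arbitrary smooth projective toric variety which send the markings to general points,
or to general translates of given subvarieties. The numbers are actual counts,
not virtual ones. In genus zero the formula holds in every degree. In higher genus it
holds in every degree if the target is twisted by a general torus bundle, or if enough
conditions are imposed on the toric boundary. It also computes the geometric Tevelev
degrees outside an explicit polyhedral region. For point conditions, the formula is
nonzero exactly when the tangent bundle is semistable with respect to the curve class.
\end{abstract}
\subjclass[2020]{14N10, 14N35, 14M25, 14H60}

\maketitle

\section{Introduction}

Let $(C,p_1,\dots,p_k)$ be a general pointed curve of genus $g$ and let $x_1,\dots,x_k$
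be general points of a smooth projective variety $X$. The number of maps $f:C\to X$ of
class $\beta$ with $f(p_i)=x_i$, when it is expected to be finite, is called a
{\it geometric Tevelev degree} of $X$.

The virtual version of this number is determined by small quantum cohomology \cite{BP}.
For toric targets, another virtual version comes from the quasimap spaces of Givental
and Morrison--Plesser \cite{G,MP}, which Ciocan-Fontanine and Kim \cite{CK} extended to
marked curves varying in moduli. Virtual numbers include contributions from degenerate
objects. They agree with the actual counts for some targets in large degree \cite{LP},
but not for all Fano varieties \cite{BLLRST}.

The actual counts have been obtained one family at a time. For $\PP^1$ they are due to
Tevelev \cite{Tev} and Cela--Pandharipande--Schmitt \cite{CPS}. For $\PP^n$ they are in
\cite{BDW,FL} in large degree and in \cite{Lian} in general. Cela and Lian treated
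certain blow-ups of projective spaces and the Hirzebruch surfaces \cite{CL1,CL2,CL3}.
Genus zero counts with tangency conditions are known for Hirzebruch surfaces \cite{CI}
and for some projective bundles \cite{LS}.

In this paper we prove one formula for all smooth projective toric varieties $X_\Sigma$,
with no positivity assumption. Let $n=\dim X_\Sigma$, introduce a variable $y_\rho$ for
each ray $\rho$ of $\Sigma$, and put $d_\rho=\beta\cdot D_\rho$. The answer is the
coefficient of $\prod_\rho y_\rho^{d_\rho}$ in
$$
\det\Big(\sum_\rho y_\rho\,\rho\otimes\rho\Big)^{g}\;
\sum_{\sigma}\frac{1}{e_\sigma(y)}
\Big(\sum_{I:\ \sigma\subset\cone(I)}|\det I|\prod_{\rho\in I}y_\rho\Big)^{k}.
$$
Here $I$ runs over sets of $n$ rays, whether or not they span a cone of $\Sigma$. The
outer sum is over the maximal cones of a nonsingular projective fan which subdivides
all cones spanned by rays, and $e_\sigma(y)$ is the product of the coordinates of
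$\sum y_\rho\rho$ in the basis of $\sigma$.

In genus zero this is the geometric Tevelev degree, for every class $\beta$. For every
genus and every class, it is the number of sections through $k$ general points of the
$X_\Sigma$-bundle associated to a general torus bundle on $C$
(Theorem \ref{main}). The same theorem allows general translates of arbitrary
subvarieties of the torus in place of points. It also gives counts of maps to $X_\Sigma$
itself, in all genera and degrees, once enough general points of $C$ are required to map
to the toric boundary (Theorem \ref{boundary}). Theorem \ref{positivity} determines when
the coefficient is nonzero.

For point conditions alone on $X_\Sigma$ itself in positive genus, our result is not
complete. We prove the formula when $(d,k)$ is far enough from finitely many explicit
polyhedral cones (Theorem \ref{tevelev}). Some restriction is needed already for $\PP^1$,
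and we do not determine the corrections near those cones.

The proof uses a compactification on which no degenerate solutions occur. A toric
quasimap with nonzero sections consists of a divisor on $C$ for each ray, together with
an isomorphism of torus bundles. The divisors already vary in a projective variety, so we
compactify only the isomorphism. We use a toric variety over which the incidence
conditions extend flatly. This is done in \S 3. Flatness gives transversality in \S 4,
and the resulting integral is evaluated in \S 5.

Several of the ingredients have precedents. Choosing the compactification according to
the cycles to be intersected is the principle of the ring of conditions \cite{DP}. For
point conditions, our auxiliary toric variety is a resolution of the Chow quotient of
\cite{KSZ}. Twisting by a general bundle to obtain enumerative numbers is used in
\cite{Holla}, and quasimaps with twisted toric targets are studied in \cite{OT}. The term
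``complete quasimap'' is taken from \cite{CL3}, where a different space is constructed
for blow-ups of projective space. A link between these counts and semistability was found
for Hirzebruch surfaces in \cite{CL2}.

\section{Reminder on toric varieties and torus bundles}

\subsection{Notations and general facts}
All varieties are over $\CC$. Let $N$ be a lattice of rank $n\geq 1$ with dual $M$, and
put $T=N\otimes\CC^*$. Let $\Sigma$ be a fan in $N_\RR$ whose toric variety $X_\Sigma$ is
smooth and projective. The set of primitive generators of its rays is $\Sigma(1)$, its
cardinality is $l$, and $D_\rho$ is the divisor attached to $\rho\in\Sigma(1)$.

The torus $\bT=(\CC^*)^{\Sigma(1)}$ acts on $V=\CC^{\Sigma(1)}$. Its orbits are
$$V_I=\{z\in V\;|\; z_\rho=0\Leftrightarrow\rho\in I\},\qquad I\subset\Sigma(1).$$
Define $\pi:\bT\to T$ by $\chi^m(\pi(z))=\prod_\rho z_\rho^{\langle m,\rho\rangle}$ for
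$m\in M$. This homomorphism has a splitting, because $\Sigma(1)$ generates $N$.

Write $H^*_\bT(\mathrm{pt})=\ZZ[y_\rho]$, where $y_\rho$ is the class of $\{z_\rho=0\}$
in $V$. We put $y^I=\prod_{\rho\in I}y_\rho$. For a vector $d=(d_\rho)$ we put
$|d|=\sum d_\rho$ and denote by $[y^d]F$ the coefficient of $\prod y_\rho^{d_\rho}$ in
$F$. The cone spanned by $I$ is $\cone(I)$, and its dimension is $\rk I$.

Let $Y$ be any smooth projective toric variety with torus $T$, on which $\bT$ acts through
$\pi$. The orbit corresponding to a cone $\tau$ of its fan is denoted by $O_\tau$. If
$\sigma$ is a maximal cone and $m_1,\dots,m_n$ is the basis dual to its generators, the
equivariant Euler class of the tangent space at $O_\sigma$ is
$$e_\sigma=\prod_{j=1}^n\Big(\sum_\rho\langle m_j,\rho\rangle y_\rho\Big).$$
The localization formula \cite{AB} says that for $P\in H^*_\bT(Y)$,
\begin{equation}\label{localization}
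\int_Y P=\sum_\sigma\frac{P|_{O_\sigma}}{e_\sigma}\in\ZZ[y_\rho].
\end{equation}
Applied to a subdivision of the fan, localization also gives
$\sum_{\sigma'\subset\sigma}1/e_{\sigma'}=1/e_\sigma$.

We call $Y$ {\it adapted} if every $\cone(I)$ is a union of cones of its fan. Every fan
has a subdivision with this property. For adapted $Y$, put
\begin{equation}\label{defF}
P_\sigma=\sum_{|I|=n,\ \sigma\subset\cone(I)}|\det I|\,y^I,\qquad
F_k=\sum_\sigma\frac{P_\sigma^k}{e_\sigma}.
\end{equation}
By passing to a common subdivision one sees that $F_k$ does not depend on $Y$. Finally, put
\begin{equation}\label{defDelta}
\Delta=\det\Big(\sum_\rho y_\rho\,\rho\otimes\rho\Big)=\sum_{|I|=n}(\det I)^2y^I.
\end{equation}
The second equality is the Cauchy--Binet formula.

\subsection{Sections of toric bundles}
Let $C$ be a smooth connected projective curve of genus $g$, and fix nonnegative integers
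$d_\rho$. Isomorphism classes of $T$-bundles on $C$ form the group $N\otimes\Pic(C)$. The
component consisting of bundles of degree $\sum d_\rho\rho\in N$ is a torsor under
$N\otimes\Jac(C)$ and has dimension $ng$. Let $\xi$ be a bundle in this component.

The fibration $X_\xi=\xi\times^TX_\Sigma$ over $C$ contains $\xi$ as an open subset. The
complement is a union of divisors, which we again denote by $D_\rho$. A section $f$ of
$X_\xi$ has {\it degree $d$} if its image meets $\xi$ and $\deg f^*D_\rho=d_\rho$ for all
$\rho$. It is {\it transverse} if, in addition, $\sum_\rho f^*D_\rho$ is reduced. When
$\xi$ is trivial, the sections of degree $d$ are the maps $C\to X_\Sigma$ which meet $T$
and have the class $\beta$ given by $\beta\cdot D_\rho=d_\rho$.

Put $S=\prod_\rho\Sym^{d_\rho}C$. A point $B=(B_\rho)$ of $S$ defines the $\bT$-bundle
$\cL_B$ of frames of the line bundles $\cO(B_\rho)$, and a canonical section $s_B$ of the
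associated $V$-bundle. We have the Abel--Jacobi map
$$a:S\longrightarrow N\otimes\Pic(C),\qquad
B\mapsto\pi_*\cL_B=\sum_\rho\rho\otimes\cO(B_\rho).$$
An isomorphism $\psi:\xi\to\pi_*\cL_B$ gives a rational section
\begin{equation}\label{section}
f=\psi^{-1}(\pi(s_B))
\end{equation}
of $\xi$, with divisor $\sum\rho\otimes B_\rho$. For trivial $\xi$, the pairs $(B,\psi)$
are the toric quasimaps from $C$ whose sections are all nonzero, see \cite{Cox,CK}.

\begin{Lemma}\label{pairs}
Every section $f$ of degree $d$ arises from a unique pair $(B,\psi)$ with
$B_\rho=f^*D_\rho$. This identifies the transverse sections with the pairs for which
$\sum B_\rho$ is reduced.
\end{Lemma}

\begin{proof}
The character $\chi^m$ has order $\langle m,\rho\rangle$ along $D_\rho$. Hence $f$, viewed
as a rational section of $\xi$, has divisor $\sum\rho\otimes f^*D_\rho$, and
(\ref{section}) determines $\psi$. Conversely, (\ref{section}) extends to a section of
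$X_\xi$ by properness. If $\sum B_\rho$ is reduced, its order at a point of $B_\rho$ is
$\rho$. At this point it therefore meets $D_\rho$ transversally and meets no other
boundary divisor.
\end{proof}

\section{Moduli of complete toric quasimaps}

\subsection{Definition and first properties}
Put $A=a^{-1}(\xi)$. The pairs $(B,\psi)$ form a $T$-torsor $\cQ^\circ\to A$. Indeed, the
universal bundle $\pi_*\cL$ on $A\times C$ differs from $\xi$ by the pull-back of a
$T$-bundle on $A$, by the universal property of the Picard scheme.

\begin{Def}
Let $Y$ be a smooth projective toric variety with torus $T$. The moduli space of
{\rm complete toric quasimaps} of degree $d$ is
$$\cQ=\cQ^\circ\times^TY.$$
\end{Def}

Thus $\cQ$ is a $Y$-bundle over $A$, and it contains $\cQ^\circ$ as an open subset. We
write its points as $[B,\psi,v]$ with $v\in Y$, where $[B,t\psi,v]=[B,\psi,tv]$ for
$t\in T$.

We say that $\xi$ is {\it regular} if $a$ is a submersion along $A$ and the points $B$
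with $\sum B_\rho$ reduced are dense in $A$. In this case $\cQ$ is smooth and proper, and
it is empty or of pure dimension $|d|+n(1-g)$.

Fix distinct points $p_1,\dots,p_k$ of $C$, with $k\geq 1$. For a sequence
$\bI=(I_1,\dots,I_k)$ of subsets of $\Sigma(1)$, put
$$S_\bI=\{B\in S\;|\; p_i\in B_\rho\Leftrightarrow\rho\in I_i\},\qquad
A_\bI=A\cap S_\bI.$$
Each $S_\bI$ is empty or of codimension $\sum|I_i|$ in $S$.

\begin{Lemma}\label{general}
A general $\xi$ is regular, and for every $\bI$ it satisfies
\begin{equation}\label{expected}
\dim A_\bI\leq |d|-ng-\sum_i|I_i|.
\end{equation}
\end{Lemma}

\begin{proof}
Apply generic smoothness to $a$. Then apply the theorem on the dimension of general fibers
to the restrictions of $a$ to each $S_\bI$ and to the divisor where $\sum B_\rho$ is not
reduced.
\end{proof}

Here and below the empty set has dimension $-\infty$.

For $p\in C$ and a point $x$ of the fiber $\xi_p$, there is an evaluation map
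$$ev_{p,x}:\cQ\longrightarrow[(V\times Y)/\bT].$$
Given $[B,\psi,v]$, choose a frame $\epsilon\in(\cL_B)_p$ and write
$$s_B(p)=z\cdot\epsilon,\qquad\psi(x)=t\cdot\pi(\epsilon),$$
with $z\in V$ and $t\in T$. The value of $ev_{p,x}$ is $(z,tv)$. Changing the frame moves
this pair by the diagonal action of $\bT$. Replacing $x$ by $t'x$ multiplies the second
entry by $t'$. If $p$ lies in no $B_\rho$, the section (\ref{section}) satisfies
\begin{equation}\label{value}
f(p)=\pi(z)\,t^{-1}x.
\end{equation}

\subsection{Incidence conditions}
Let $Z\subset T$ be a closed irreducible subvariety of codimension $c$. In view of
(\ref{value}), we define $\Gamma_Z\subset V\times Y$ to be the closure of
$$\{(z,t)\in\bT\times T\;|\;\pi(z)t^{-1}\in Z\}.$$
It is $\bT$-invariant of codimension $c$, so it has a class
$$P_Z\in H^{2c}_\bT(V\times Y)=H^{2c}_\bT(Y).$$

\begin{Lemma}\label{flat}
Given finitely many subvarieties $Z$, there is an adapted $Y$ for which all the projections
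$\Gamma_Z\to Y$ are flat.
\end{Lemma}

\begin{proof}
Let $T$ act on $\PP(V\oplus\CC)$ through a splitting of $\pi$, and let $\overline Z$ be
the closure of $\pi^{-1}(Z)$ in this projective space. The map $t\mapsto t\overline Z$
from $T$ to the Hilbert scheme $H$ is equivariant. The normalization of the closure of its
graph in $X_\Sigma\times H$ is therefore a projective toric variety. Choose an adapted $Y$
dominating these toric varieties for all the given $Z$. The pull-back to $Y$ of the
universal family over $H$ is flat, hence is the closure of its restriction to $T$. Its
intersection with $V\times Y$ is $\Gamma_Z$.
\end{proof}

From now on $Y$ is chosen in this way. The restriction $P_{Z,\sigma}$ of $P_Z$ to a fixed
point $O_\sigma$ is then the class in $H^*_\bT(V)$ of the fiber of $\Gamma_Z$. This fiber
is $\bT$-invariant, so $P_{Z,\sigma}$ is a combination of the monomials $y^I$, $|I|=c$,
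with nonnegative integer coefficients. In other words, it is the multidegree of an initial
ideal of the closure of $\pi^{-1}(Z)$.

\begin{Lemma}\label{point}
If $Z=\{1\}$, then $P_{Z,\sigma}$ is the polynomial $P_\sigma$ of (\ref{defF}).
\end{Lemma}

\begin{proof}
Take $w\in N$ in the interior of $\sigma$. By flatness, the fiber over $O_\sigma$ is the
limit as $\lambda\to 0$ of the closure of $\{\pi(z)=\lambda^w\}$.

Let $|I|=n$. To find the multiplicity of the limit along $V_I$, intersect with the
transversal slice obtained by giving general nonzero values to the $z_\rho$ with
$\rho\notin I$. The multiplicity is the number of intersection points for which
$(z_\rho)_{\rho\in I}\to 0$ as $\lambda\to 0$. If $I$ is linearly dependent, the
intersection is empty for general $\lambda$. Otherwise it consists of $|\det I|$ reduced
points. Writing $w=\sum_{\rho\in I}w_\rho\rho$, their coordinates $z_\rho$ are nonzero
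constant multiples of $\lambda^{w_\rho}$. They tend to the origin exactly when all
$w_\rho$ are positive, which is equivalent to $\sigma\subset\cone(I)$.
\end{proof}

\section{Transversality}

Fix irreducible subvarieties $Z_1,\dots,Z_k\subset T$ whose codimensions $c_i$ satisfy
$$\sum_i c_i=|d|+n(1-g).$$
Given $x=(x_1,\dots,x_k)\in\prod_i\xi_{p_i}$, a {\it solution} is a point of $\cQ$ which
$ev_{p_i,x_i}$ maps to $[\Gamma_{Z_i}/\bT]$ for every $i$.

\subsection{The boundary}
The space $\cQ$ is the disjoint union of the strata
$$\cQ_{\bI,\tau}=\{[B,\psi,v]\;|\;B\in A_\bI,\ v\in O_\tau\}.$$
The {\it open stratum} is the one with $\tau=0$ and all $I_i$ empty. The others are
{\it boundary strata}. We say that a stratum is {\it avoided} if it contains no solution
for general $x$.

\begin{Lemma}\label{avoided}
A boundary stratum $\cQ_{\bI,\tau}$ for which (\ref{expected}) holds is avoided.
\end{Lemma}

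\begin{proof}
Put $W_i=\Gamma_{Z_i}\cap(V_{I_i}\times O_\tau)$. We may assume that all $W_i$ are
nonempty. Let $b_i$ be the codimension of $W_i$ in $V_{I_i}\times O_\tau$. The fibers of
$\Gamma_{Z_i}\to Y$ have dimension $l-c_i$ by flatness, so
$$b_i\geq c_i-|I_i|.$$
If $\tau=0$ and $I_i\neq\emptyset$ the inequality is strict, because $W_i$ is then nowhere
dense in $\Gamma_{Z_i}$.

The group $\bT$ preserves $W_i$ and acts transitively on $V_{I_i}$. Hence $W_i$ meets
{\it every} slice $\{z\}\times O_\tau$ in codimension $b_i$. Varying $x_i$ translates the
second entry of $ev_{p_i,x_i}$, and $T$ acts transitively on $O_\tau$. So for each point
of the stratum, the set of $x$ for which it is a solution has dimension $nk-\sum b_i$.

By (\ref{expected}), the stratum has dimension at most $\sum(c_i-|I_i|)-\dim\tau$. The
pairs consisting of an $x$ and a solution in the stratum therefore form a set of dimension
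at most
$$nk-\dim\tau-\sum_i\big(b_i-c_i+|I_i|\big)<nk.$$
This set cannot dominate $\prod\xi_{p_i}$, which has dimension $nk$.
\end{proof}

\subsection{The open stratum}

\begin{Prop}\label{enumerative}
Assume that $\xi$ is regular and that all boundary strata are avoided. Then for general $x$
the solutions are exactly the sections $f$ of degree $d$ with $f(p_i)\in Z_ix_i$ for all
$i$. They are transverse, they lie outside any given nowhere dense closed subset of $\cQ$,
and their number is
$$\int_\cQ\prod_{i=1}^k ev_{p_i,x_i}^*P_{Z_i}.$$
\end{Prop}

\begin{proof}
On the open stratum, which is smooth, (\ref{section}) defines a morphism
$(f(p_1),\dots,f(p_k))$ to the $T^k$-torsor $\prod\xi_{p_i}$. By (\ref{value}), the
solutions form the preimage of $\prod Z_ix_i$. By Kleiman's theorem \cite{Kl}, the
preimage of a general translate is a transversal intersection of the expected dimension,
which is zero, and it misses any given subset of smaller dimension than $\cQ$. In
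particular $\sum B_\rho$ is reduced at every solution. Lemma \ref{pairs} now identifies
solutions with sections.

The product of the classes $ev_{p_i,x_i}^*P_{Z_i}$ is supported on the set of solutions in
the proper space $\cQ$. All of these lie in the open stratum, and each contributes $1$.
\end{proof}

\section{Complete quasimap integrals}

\subsection{Degrees of Abel--Jacobi maps}

\begin{Lemma}\label{AJ}
Let $j=(j_\rho)$ be nonnegative integers with $|j|=ng$. The degree of
$\prod_\rho\Sym^{j_\rho}C\to N\otimes\Pic(C)$ over the corresponding component is
$[y^j]\Delta^g$.
\end{Lemma}

\begin{proof}
List each $\rho$ exactly $j_\rho$ times as $\rho_1,\dots,\rho_{ng}$, and consider first
the map from $C^{ng}$. Choose a basis $m_1,\dots,m_n$ of $M$ and a symplectic basis
$\alpha_s,\alpha'_s$ $(1\leq s\leq g)$ of $H^1(C,\ZZ)$. The point class of
$N\otimes\Jac(C)$ pulls back to
$$\prod_{s=1}^g\prod_{\mu=1}^n
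\Big(\sum_\nu\langle m_\mu,\rho_\nu\rangle\,\mathrm{pr}_\nu^*\alpha_s\Big)
\Big(\sum_\nu\langle m_\mu,\rho_\nu\rangle\,\mathrm{pr}_\nu^*\alpha'_s\Big).$$
A term has nonzero integral only if each factor of $C^{ng}$ receives both $\alpha_s$ and
$\alpha'_s$ for a single $s$. The degree is therefore
$$\sum_{K_1\sqcup\dots\sqcup K_g}\ \prod_{s=1}^g\det(\rho_\nu:\nu\in K_s)^2,$$
the sum being over ordered partitions of $\{1,\dots,ng\}$ into sets of size $n$. By
Cauchy--Binet, this is the coefficient of $\prod_\nu u_\nu$ in
$\det(\sum u_\nu\,\rho_\nu\otimes\rho_\nu)^g$. The last polynomial is $\Delta^g$ evaluated
at $y_\rho=\sum_{\rho_\nu=\rho}u_\nu$, so the coefficient equals
$\prod j_\rho!\cdot[y^j]\Delta^g$. Passing to symmetric products divides the degree by
$\prod j_\rho!$.
\end{proof}

\subsection{The formula}

\begin{Prop}\label{integral}
If $\xi$ is regular, then
$$\int_\cQ\prod_i ev_{p_i,x_i}^*P_{Z_i}=
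[y^d]\ \Delta^g\sum_\sigma\frac{\prod_iP_{Z_i,\sigma}}{e_\sigma}.$$
\end{Prop}

\begin{proof}
The maps $ev_{p,x}$ form a family parametrized by the total space of $\xi$, which is
connected. Hence they all induce the same map on cohomology, and we may use
$ev_{p_1,x_1}$ for every factor. The point $x_1$ identifies $\cQ$ with the $Y$-bundle over
$A$ associated to the $\bT$-bundle $\cL|_{A\times\{p_1\}}$. So the push-forward of the
integrand to $A$ is $F(h)$, where
$$F=\int_Y\prod_iP_{Z_i}=\sum_\sigma\frac{\prod_iP_{Z_i,\sigma}}{e_\sigma}$$
by (\ref{localization}), and $h_\rho$ is the class of the divisor $\{p_1\in B_\rho\}$ in
$S$. The polynomial $F$ is homogeneous of degree $|d|-ng$.

A monomial $\prod h_\rho^{r_\rho}$ of this degree is represented on $S$ by the locus where
each $B_\rho$ contains $r_\rho$ fixed distinct points. This locus is
$\prod\Sym^{d_\rho-r_\rho}C$, and it is empty if some $r_\rho>d_\rho$. Since $\xi$ is
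regular, the class of $A$ is the pull-back under $a$ of the point class. Lemma \ref{AJ}
gives
$$\int_A\prod_\rho h_\rho^{r_\rho}=[y^{d-r}]\Delta^g.$$
Summing over the monomials of $F$, we get $\int_AF(h)=[y^d]\Delta^gF$.
\end{proof}

\begin{Thm}\label{main}
Let $X_\Sigma$ be any smooth projective toric variety, let $(C,p_1,\dots,p_k)$ be any
smooth pointed curve of genus $g$ with $k\geq 1$, and let $\xi$ be a general $T$-bundle of
degree $\sum d_\rho\rho$. Let $Z_i\subset T$ be irreducible subvarieties whose codimensions
add up to $|d|+n(1-g)$. For general $x_i\in\xi_{p_i}$, the number of sections $f$ of
$X_\xi$ of degree $d$ with $f(p_i)\in Z_ix_i$ is
$$[y^d]\ \Delta^g\sum_\sigma\frac{\prod_iP_{Z_i,\sigma}}{e_\sigma}.$$
All these sections are transverse and count with multiplicity one. In particular, if
$|d|=n(g+k-1)$, the number of sections with $f(p_i)=x_i$ is
$$[y^d]\,\Delta^gF_k.$$
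\end{Thm}

\begin{proof}
By Lemmas \ref{general} and \ref{avoided}, Proposition \ref{enumerative} applies. Its
integral is computed by Proposition \ref{integral}, and Lemma \ref{point} gives the last
assertion.
\end{proof}

On $\PP^1$ the only $T$-bundle of degree zero is the trivial one. Moreover, no map meeting
$T$ can have $\beta\cdot D_\rho<0$. We obtain the following.

\begin{Cor}\label{genus0}
Let $\beta\in H_2(X_\Sigma,\ZZ)$ satisfy $\int_\beta c_1(T_{X_\Sigma})=n(k-1)$, and put
$d_\rho=\beta\cdot D_\rho$. The genus zero geometric Tevelev degree of $X_\Sigma$ in class
$\beta$ is $[y^d]F_k$.
\end{Cor}

In the next two examples, $H_j$ is the complete symmetric polynomial of degree $j$.

\begin{EG}\label{projective}
For $\PP^n$ we may take $Y=\PP^n$. With $v_i=1/y_i$,
$$F_k=(y_0\cdots y_n)^{k-1}H_{k-1}(v),\qquad\Delta=(y_0\cdots y_n)H_1(v).$$
In degree $\delta$, where $(n+1)\delta=n(g+k-1)$, the count is the coefficient of
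$(v_0\cdots v_n)^{\delta/n}$ in $H_1^gH_{k-1}$. For $\delta\geq ng$ it equals $(n+1)^g$,
the number found in \cite{BDW,FL}.
\end{EG}

\begin{EG}
Every toric surface is itself adapted. Consider the Hirzebruch surface with rays
$\rho_1=(1,0)$, $\rho_2=(-1,-b)$, $\rho_3=(0,1)$, $\rho_4=(0,-1)$, where $b\geq 1$. The
four polynomials $P_\sigma$ are
$$y_1y_3,\qquad y_2y_3,\qquad y_1(y_4+by_2),\qquad y_2(y_4+by_1).$$
Hence $\Delta=b^2y_1y_2+(y_1+y_2)(y_3+y_4)$ and
$$F_k=\frac{y_1^kH_{k-1}(y_3,y_4+by_2)-y_2^kH_{k-1}(y_3,y_4+by_1)}{y_1-y_2}.$$
The genus zero count is
$$b^{\,k-1-d_3-d_4}\binom{k-1-d_3}{d_4}$$
if $d_1\leq k-1$ and $d_3+d_4\leq k-1$, and it is zero otherwise; compare \cite{CI}.
\end{EG}

\begin{Rmk}
Apart from Lemma \ref{pairs}, the proof of Theorem \ref{main} uses only that $\Sigma(1)$
is a finite set of nonzero vectors generating $N$. For any such set, the same formula
counts the rational sections of $\xi$ with divisor $\sum\rho\otimes B_\rho$, where
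$\sum B_\rho$ is reduced. It therefore also covers arbitrary tangency conditions along the
toric boundary.
\end{Rmk}

\section{Positivity}

\subsection{The generalized Jacobian}
Put $\gamma=g+k-1$ and $C^\circ=C\setminus\{p_1,\dots,p_k\}$. Let $J$ be the group of line
bundles on $C$ together with an identification of their fibers at all the $p_i$. Its
identity component is a generalized Jacobian of dimension $\gamma$, with Lie algebra
$$\mathfrak j=H^0(C,\omega_C(p_1+\dots+p_k))^\vee.$$
The derivative of $q\mapsto\cO(q)$ at a point of $C^\circ$ is evaluation of differentials
at $q$, which we denote by $\kappa(q)$; see \cite{Serre}. The vectors $\kappa(q)$ are
defined up to scale, and they span $\mathfrak j$. Consider the map
$$\Phi:\prod_\rho\Sym^{d_\rho}C^\circ\longrightarrow N\otimes J,\qquad
B\mapsto\sum_\rho\rho\otimes\cO(B_\rho).$$

\begin{Lemma}\label{rank}
For every $d$, the rank of $d\Phi$ at a general point is
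$$\min_{U\subset N_\QQ}\Big(\gamma\dim U+\sum_{\rho\notin U}d_\rho\Big),$$
where $U$ runs over linear subspaces.
\end{Lemma}

\begin{proof}
We use Rado's theorem \cite{Rado}, in its defect form. For subsets $E_1,\dots,E_s$ of a
finite-dimensional vector space, the largest dimension spanned by a choice of one vector
from each $E_\nu$ is
$$\min_{K\subset\{1,\dots,s\}}
\Big(\dim\mathrm{span}\bigcup_{\nu\in K}E_\nu+s-|K|\Big).$$
List each $\rho$ exactly $d_\rho$ times as $\rho_1,\dots,\rho_{|d|}$. We may compute the
generic rank on $(C^\circ)^{|d|}$, where the image of the differential at $(q_\nu)$ is
spanned by the vectors $\rho_\nu\otimes\kappa(q_\nu)$. Apply the theorem to
$E_\nu=\rho_\nu\otimes\kappa(C^\circ)$. The sets indexed by $K$ span $U\otimes\mathfrak j$,
where $U$ is the span of the $\rho_\nu$ with $\nu\in K$. For given $U$, the minimum is
attained when $K$ contains every $\nu$ with $\rho_\nu\in U$.
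\end{proof}

\subsection{Semistability}

\begin{Thm}\label{positivity}
Let $d_\rho\geq 0$ and $|d|=n(g+k-1)$. Then $[y^d]\Delta^gF_k$ is positive if and only if
\begin{equation}\label{semistable}
\sum_{\rho\in U}d_\rho\leq(g+k-1)\dim U
\end{equation}
for every subspace $U\subset N_\QQ$.
\end{Thm}

\begin{proof}
The points $x_i$ identify the fibers $\xi_{p_i}$, so a general pair $(\xi,x)$ defines a
general point of a component of $N\otimes J$. By (\ref{value}), the solutions for point
conditions correspond to the fiber of $\Phi$ over this point. Thus the count of Theorem
\ref{main} is positive exactly when $\Phi$ dominates that component. This happens exactly
when $d\Phi$ has generic rank $n\gamma=|d|$, which by Lemma \ref{rank} is equivalent to
(\ref{semistable}).
\end{proof}

The saturated invariant subsheaves of $T_{X_\Sigma}$ correspond to subspaces $U$. They have
rank $\dim U$ and first Chern class $\sum_{\rho\in U}D_\rho$, see \cite{HNS}. So when $d$
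comes from a class $\beta$, condition (\ref{semistable}) says that no invariant subsheaf
has larger $\beta$-slope than $T_{X_\Sigma}$.

The lemma also determines the splitting type of the tangent bundle on a general rational
curve.

\begin{Cor}
Let $f:\PP^1\to X_\Sigma$ be a general map of class $\beta$ whose image meets $T$. For
every $k\geq 1$,
$$h^0\big(\PP^1,f^*T_{X_\Sigma}(-k)\big)=
\max_{U\subset N_\QQ}\Big(\sum_{\rho\in U}\beta\cdot D_\rho-(k-1)\dim U\Big).$$
\end{Cor}

\begin{proof}
Near $f$, the space of maps is a $T$-torsor over $S$. The left side is the dimension of the
kernel of the derivative of evaluation at $p_1,\dots,p_k$. Evaluation at $p_1$ trivializes
the torsor, so this kernel is $\ker d\Phi$. Now apply Lemma \ref{rank}.
\end{proof}

\section{Maps to $X_\Sigma$ in positive genus}

In this section $g\geq 1$, the curve $C$ is arbitrary, and $\beta$ is a class with
$d_\rho=\beta\cdot D_\rho\geq 0$.

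\subsection{Conditions on the toric boundary}

\begin{Thm}\label{boundary}
Choose integers $0\leq b_\rho\leq d_\rho$ such that the rays with $b_\rho>g$ span $N_\QQ$.
Let $q_{\rho,j}$, $1\leq j\leq b_\rho$, be general points of $C$. Let $Z_i\subset T$ be
irreducible subvarieties whose codimensions add up to $|d|-|b|+n(1-g)$. For general
$x_i\in T$, the number of maps $f:C\to X_\Sigma$ of class $\beta$ with
$$f(q_{\rho,j})\in D_\rho,\qquad f(p_i)\in Z_ix_i$$
is
$$[y^{d-b}]\ \Delta^g\sum_\sigma\frac{\prod_iP_{Z_i,\sigma}}{e_\sigma}.$$
\end{Thm}

\begin{proof}
Put $\xi=-\sum_\rho\rho\otimes\cO(\sum_jq_{\rho,j})$. Even when one of the points
$q=q_{\rho,j}$ is held fixed, at least $g$ others remain on each of $n$ independent rays.
By Jacobi inversion, $\xi$ is then a general bundle of its degree. So Theorem \ref{main}
applies to $\xi$ in degree $d-b$. For the same reason, the locus of $B\in A$ containing any
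given $q$ is nowhere dense. By Proposition \ref{enumerative}, every solution has
$\sum B_\rho$ reduced and disjoint from all the $q_{\rho,j}$.

Adding $\sum_jq_{\rho,j}$ to $B_\rho$ turns a solution into a pair of degree $d$ for the
trivial bundle. By Lemma \ref{pairs}, this pair is a map with the required properties.
Conversely, every such map gives a solution by removing these points from $f^*D_\rho$.
\end{proof}

\subsection{Geometric Tevelev degrees}
For the trivial bundle, inequality (\ref{expected}) may fail. We now determine the degrees
in which this failure can affect the count.

For $I\subset\Sigma(1)$, put $w(I)=\sum_{\rho\in I}\rho$. Let $U\subsetneq N_\QQ$ be a
subspace spanned by vectors of the form $w(I)$, and let $c\in N_\RR$.

\begin{Def}
A set $I\subset\Sigma(1)$ is {\rm $(U,c)$-admissible} if
\begin{itemize}
\item $I$ is linearly independent and $c$ lies in the relative interior of $\cone(I)$,
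\item $I$ spans $N_\QQ/U$ and $w(I)\in U$.
\end{itemize}
The {\rm exceptional cone} $\cE(U,c)\subset\RR^{\Sigma(1)}\times\RR$ consists of the pairs
$(d,k)$ for which there are real numbers $k_I\geq 0$, indexed by the admissible sets, with
$$k=\sum_Ik_I,\qquad d_\rho\geq\sum_{I\ni\rho}k_I\ \text{ for all }\rho,$$
and with equality for $\rho\notin U$.
\end{Def}

There are finitely many exceptional cones, and they depend only on $\Sigma(1)$.

\begin{Thm}\label{tevelev}
There is a constant $R$, depending only on $\Sigma$ and $g$, with the following property.
Suppose that $|d|=n(g+k-1)$ and that $(d,k)$ has distance greater than $R$ from every
exceptional cone. Then for general $p_i\in C$ and general $x_i\in X_\Sigma$, the number of
maps $f:C\to X_\Sigma$ of class $\beta$ with $f(p_i)=x_i$ is
$$[y^d]\,\Delta^gF_k.$$
\end{Thm}

\begin{proof}
The exceptional cones contain the origin, so by taking $R$ large we may assume that
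$k>2gl+1$.

Suppose first that some nonzero $m\in M$ vanishes on all rays with $d_\rho>2g$. The divisor
of the rational function $\chi^m\circ f$ then depends on at most $2gl$ parameters. So this
function cannot take $k$ general values at the $p_i$, and there are no maps. On the other
hand, (\ref{semistable}) fails for $U=m^\perp$, so the coefficient is zero as well.

We may therefore assume that the rays with $d_\rho>2g$ span $N_\QQ$. By Propositions
\ref{enumerative} and \ref{integral} and Lemma \ref{point}, it suffices to show that the
trivial bundle is regular and that all boundary strata are avoided.

\medskip
{\it Regularity.} The image of $da$ at $B$ is annihilated exactly by those
$\eta\in M\otimes H^0(C,\omega_C)$ for which each differential $\langle\eta,\rho\rangle$
vanishes on $B_\rho$. A nonzero differential has $2g-2$ zeros, so $\eta=0$, and $a$ is a
submersion. The locus where $\sum B_\rho$ is not reduced is covered by varieties
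$C\times\prod\Sym^{d'_\rho}C$ with $|d'|=|d|-2$ and $d'_\rho\geq d_\rho-2$. By the same
argument $a$ is a submersion on each of them. Hence this locus meets $A$ in dimension at
most $|d|-ng-1$.

\medskip
{\it Strata of the expected dimension.} Fix a boundary stratum $\cQ_{\bI,\tau}$, and put
$$j_\rho=d_\rho-\#\{i\;|\;\rho\in I_i\}.$$
A point of $A_\bI$ is given by residual divisors $E_\rho\in\Sym^{j_\rho}C$ such that
\begin{equation}\label{residual}
\sum_iw(I_i)\otimes\cO(p_i)+\sum_\rho\rho\otimes\cO(E_\rho)=0.
\end{equation}
Let $U$ be spanned by the rays with $j_\rho>2g-2$, together with the vectors which occur as
$w(I_i)$ for more than $2g-2$ indices $i$.

Suppose that $U=N_\QQ$. Regard the left side of (\ref{residual}) as a function of both the
$E_\rho$ and the distinct points $p_i$. If $\eta$ annihilates the image of its derivative,
then $\langle\eta,\rho\rangle$ vanishes on $E_\rho$ and $\langle\eta,w(I_i)\rangle$
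vanishes at $p_i$. Hence $\eta$ pairs to zero with $U$, and $\eta=0$. The function is thus
a submersion, and for general $p_i$ we get $\dim A_\bI\leq|j|-ng$. This is
(\ref{expected}), so the stratum is avoided by Lemma \ref{avoided}.

\medskip
{\it The remaining strata.} Suppose that $U\neq N_\QQ$ and that the stratum is not avoided.
Choose $c$ in the relative interior of $\tau$. We will show that $I_i$ is
$(U,c)$-admissible for all but a bounded number of indices $i$.

Let $(z,v)\in\Gamma_{\{1\}}\cap(V_{I_i}\times O_\tau)$. It is the limit of an arc
$(z(\lambda),\pi(z(\lambda)))$ with $z(\lambda)\in\bT$. The order of $z_\rho(\lambda)$ is
positive for $\rho\in I_i$ and zero otherwise, and the order of $\pi(z(\lambda))$ lies in
the relative interior of $\tau$. So the relative interiors of $\tau$ and $\cone(I_i)$ meet.
Since $Y$ is adapted, $\tau\subset\cone(I_i)$, and $c$ lies in the relative interior of
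$\cone(I_i)$. Moreover, if $m\in M$ vanishes on $I_i$, then
\begin{equation}\label{character}
\chi^m(v)=\prod_{\rho\notin I_i}z_\rho^{\langle m,\rho\rangle},
\end{equation}
both sides being finite and nonzero. The other three requirements for admissibility fail
only for boundedly many $i$, as follows.

$(i)$ By (\ref{character}), a point of the stratum which is a solution confines $x_i$ to a
subset of dimension $\rk I_i$. Since the stratum is not avoided,
$$\sum_i(n-\rk I_i)\leq\dim\cQ_{\bI,\tau}\leq|j|+n=n(g+k)-\sum_i|I_i|.$$
Thus $\sum(|I_i|-\rk I_i)\leq ng$, and at most $ng$ of the $I_i$ are linearly dependent.

$(ii)$ Let $I$ be a set which does not span $N_\QQ/U$. Choose $m\neq 0$ vanishing on $I$
and on $U$. For $B\in A_\bI$, let $\phi$ be a rational function with divisor
$\sum\langle m,\rho\rangle B_\rho$. It is determined up to scale by the $E_\rho$ with
$\rho\notin U$, hence by at most $l(2g-2)$ parameters. By (\ref{character}), at a solution
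the numbers $\chi^m(x_i)$ with $I_i=I$ agree with the $\phi(p_i)$ up to a common factor.
As $x$ is general, there are at most $l(2g-2)+1$ such indices.

$(iii)$ By the definition of $U$, at most $2^l(2g-2)$ indices have $w(I_i)\notin U$.

\medskip
Hence $I_i$ is admissible for all but at most
$$R_0=ng+2^l\big((l+1)(2g-2)+1\big)$$
indices. For admissible $I$, let $k_I$ be the number of $i$ with $I_i=I$. Then
$0\leq k-\sum k_I\leq R_0$. The differences $d_\rho-\sum_{I\ni\rho}k_I$ are nonnegative,
and they are at most $R_0+2g-2$ for $\rho\notin U$. So $(d,k)$ lies within a bounded
distance of $\cE(U,c)$. For $R$ large this is a contradiction.
\end{proof}

\begin{EG}
Let $X_\Sigma$ be a surface for which no $m\in M$ takes the values $\pm1$ on all rays. Then
the classes not covered by Theorem \ref{tevelev} lie within a bounded distance of finitely
many hyperplanes in $H_2(X_\Sigma,\RR)$.

Indeed, a cone with no admissible sets excludes only bounded $k$. Otherwise $U=m^\perp$ is
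a line, with $m$ primitive, and each admissible set is a pair of rays on which $m$ takes
opposite nonzero values. Near $\cE(U,c)$, the class $\beta$ then has bounded degree on each
of the divisors
$$\sum_{\rho\in U}D_\rho,\qquad
\sum_{\langle m,\rho\rangle=h}D_\rho-\sum_{\langle m,\rho\rangle=-h}D_\rho\quad(h>0).$$
Suppose all of these were principal. Then $U$ would contain no ray, and by hypothesis at
least two values of $h$ would occur. This would give two nonzero linear forms such that
every ray lies in the kernel of one of them. So $X_\Sigma$ would be $\PP^1\times\PP^1$,
which the hypothesis excludes.
\end{EG}

\begin{Rmk}
$(a)$ Some restriction on the degree is necessary in Theorem \ref{tevelev}. For $\PP^1$
with $g=2$, degree $2$ and $k=3$, the only map is the hyperelliptic one, while Example
\ref{projective} gives $4$.

$(b)$ For an arbitrary fan we do not claim that the excluded classes lie near a union of
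hyperplanes. In every degree, however, $[y^d]\Delta^gF_k$ is the degree of $\Phi$. It is
therefore an upper bound for the number of isolated transverse maps with $f(p_i)=x_i$.
\end{Rmk}

\end{document}
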